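# Parametrization of local biholomorphisms at arbitrary points of real analytic submanifolds

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

Let $M\subset\mathbb C^N$ be a connected real analytic submanifold and $p\in M$. The *stability group* $\operatorname{Aut}(M,p)$ consists of the germs of biholomorphisms of $(\mathbb C^N,p)$ that preserve $M$. We say that $M$ has *finite jet determination* at $p$ if, for some $k$, the elements of this group are determined by their $k$-jets at $p$.

A generic $M$ is *holomorphically nondegenerate* if no nonzero germ of a holomorphic vector field is tangent to it. It is *minimal* at $p$ if no submanifold of $M$ through $p$ has smaller dimension and the same CR dimension. A hypersurface is thus nonminimal at $p$ when it contains a complex hypersurface through $p$. For these notions, and for finite nondegeneracy, see [BER3].

Baouendi, Ebenfelt and Rothschild [BER1, Theorem 1] proved that, at a $k_0$-nondegenerate point of a hypersurface, the $2k_0$-jet maps $\operatorname{Aut}(M,p)$ homeomorphically onto a closed, totally real Lie subgroup of the jet group. In this paper we remove every hypothesis at the point $p$. We show (Theorem 1) that if $M$ has finite jet determination on some nonempty open subset, then at *every* point the stability group embeds in this way in a jet group, and its elements depend analytically on their jets. The hypothesis is clearly necessary. The codimension is arbitrary, and $p$ may be a nonminimal point or a CR singularity.

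For a hypersurface, the conclusion holds precisely when $M$ is holomorphically nondegenerate (Corollary 1.1). In higher codimension it holds for all holomorphically nondegenerate generic submanifolds that are minimal somewhere (Corollary 1.2). If such a manifold is compact, its global automorphism group is a Lie group (Theorem 3).

These questions have been studied extensively since the work of Chern and Moser [CM]. The theorem of [BER1] was extended to higher codimension in [Z1] and [BER4], and to essentially finite minimal manifolds by Lamel and Mir [LM1]. The most general parametrization theorem known to us is that of Juhlin and Lamel [JL1], for holomorphically nondegenerate CR manifolds that are *minimal at $p$*.

At nonminimal points of hypersurfaces, finite jet determination was proved by Ebenfelt, Lamel and Zaitsev [ELZ] in $\mathbb C^2$, by Lamel and Mir [LM2] when the Levi form is somewhere nondegenerate, and by Juhlin [J] under holomorphic nondegeneracy. Parametrizations or normal forms at such points were obtained for particular classes in $\mathbb C^2$; see [K], [JL2], [EKL]. To our knowledge, Corollary 1.1 is new already in $\mathbb C^2$, and in higher codimension even the finite jet determination contained in Corollary 1.2 is new. For background on the latter problem see [BMR] and the survey [LM3].

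The difficulty at nonminimal points is that formal automorphisms can diverge, as Kossovskiy and Shafikov [KS] discovered. One has to show that a limit of convergent automorphisms cannot be one of the divergent ones. We use singular complete systems and a reduction to ordinary differential equations, a strategy due to Ebenfelt [E] and to [ELZ]. Our system comes from an algebraic group action on jets, in the spirit of Gromov [G]. The main new step is a uniform lower bound for the radii of convergence of those solutions of a singular equation that do converge (Proposition 3.4).

Unlike [BER1], the method gives neither an explicit jet order nor explicit equations for the image. No bound for the order in terms of $N$ alone is possible [Z2], and the image need not be real algebraic (§6).

## §1 Jets of biholomorphisms at arbitrary points

Let $G^k$ be the complex algebraic group of $k$-jets of biholomorphisms of $(\mathbb C^N,0)$, with the derivatives at $0$ as coordinates. For an invertible germ $H$ at $p$, let $\eta^k(H)=\eta_p^k(H)\in G^k$ be the $k$-jet of $Z\mapsto H(p+Z)-H(p)$. The jet $\mathbf 1$ of the identity is called *trivial*.

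A set of holomorphic germs at $p$ is *bounded* if its members extend to one ball about $p$ and have a common bound there. This is the case as soon as every sequence in the set has a bounded subsequence. Germs carry the usual inductive limit topology, in which a sequence converges if it extends to one ball and converges uniformly there.

If $M'$ is a real analytic submanifold with $\dim M'=\dim M$, we write $\mathcal F(M,p;M',p')$ for the set of germs of biholomorphisms sending $(M,p)$ to $(M',p')$. We write $\operatorname{hol}_0(M,p)$ for the real space of germs of holomorphic vector fields that vanish at $p$ and have real part tangent to $M$. Finally, $k(M,p)$ is the least $k\ge1$ such that the identity is the only *formal* automorphism of $(M,p)$ with trivial $k$-jet; it is $\infty$ if there is no such $k$.

Our hypothesis is the following, in which the jet order may vary with the point.

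**(D)** *$M$ has finite jet determination at each point of some nonempty open set $O\subset M$.*

**Theorem 1.** *Let $M\subset\mathbb C^N$ be a connected real analytic submanifold satisfying* (D), *and let $p$ be any point of $M$. Then $k(M,p)<\infty$. For every $k\ge k(M,p)$ and every $\mathcal F=\mathcal F(M,p;M',p')$ the following hold.*

(a) *The map $\eta^k$ is a homeomorphism of $\mathcal F$ onto a closed real analytic submanifold $\Sigma\subset G^k$. For $\mathcal F=\operatorname{Aut}(M,p)$, $\Sigma$ is a Lie subgroup, and the $k$-jet identifies $\operatorname{hol}_0(M,p)$ with its Lie algebra. In general $\Sigma$ is empty or a coset of this subgroup.*

(b) *There is a real analytic map $\Psi(Z,\Lambda)$, holomorphic in $Z$ and defined near $\{p\}\times\Sigma$ in $\mathbb C^N\times G^k$, such that $H=\Psi(\cdot,\eta^k(H))$ for all $H\in\mathcal F$.*

(c) *If $k$ is large enough, depending only on $(M,p)$, then $\Sigma$ is totally real.*

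At a $k_0$-nondegenerate point of a hypersurface, $k(M,p)\le 2k_0$ by [BER1, Theorems 1 and 5]. So (a) and (b) hold there with the jet order of [BER1].

**Corollary 1.1.** *Let $M\subset\mathbb C^N$, $N\ge2$, be a connected real analytic hypersurface and $p\in M$. The conclusions of Theorem 1 hold at $p$ if and only if $M$ is holomorphically nondegenerate.*

**Corollary 1.2.** *Let $M\subset\mathbb C^N$ be a connected, holomorphically nondegenerate, generic real analytic submanifold that is minimal at some point. Then the conclusions of Theorem 1 hold at every point of $M$.*

Indeed, the manifolds of Corollary 1.2, which include the holomorphically nondegenerate hypersurfaces of Corollary 1.1, are minimal and finitely nondegenerate on a dense open set. At such points finite jet determination holds by [BER2], which gives (D). The converse in Corollary 1.1 is contained in [BER1, Corollary 1.3].

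We shall derive Theorem 1 from a convergence theorem in which the target point is allowed to move.

**Theorem 2.** *Let $M$ and $p$ be as in Theorem 1. There is an integer $m$ with the following property. Let $M'\subset\mathbb C^N$ be a real analytic submanifold with $\dim M'=\dim M$, and let $H_\nu$ be germs at $p$ of biholomorphisms sending $M$ into $M'$. If $H_\nu(p)$ converges in $M'$ and $\eta^m(H_\nu)$ converges in $G^m$, then $H_\nu$ converges to a germ of a biholomorphism sending $M$ into $M'$.*

The proofs occupy §§2–4.

## §2 First part of the proof: a singular complete system

Let $d$ be the real codimension of $M$, and let $\mathcal M\subset\mathbb C^{2N}$ be its local complexification, with variables $x=(Z,\zeta)$. We identify $q\in M$ with $(q,\bar q)$, so that $M$ is maximally totally real in $\mathcal M$. By a *defining function* we mean any holomorphic submersion $\rho$ to $\mathbb C^d$ with zero set $\mathcal M$. A local biholomorphism $H$ sends $M$ into $M'$ exactly when its complexification $h(Z,\zeta)=(H(Z),\bar H(\zeta))$ satisfies $\rho'\circ h=A\rho$ for some invertible holomorphic matrix $A$.

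Let $\mathcal R_s=\mathbb C[x]/(x)^{s+1}$. When $s$ is understood, $\rho_x\in\mathcal R_s^d$ denotes the Taylor polynomial of degree $s$ of $\rho(x+\cdot)$. The group $G^s\times G^s$ acts on $\mathcal R_s$, the first factor on $Z$ and the second on $\zeta$. For $\sigma\in\mathcal R_s^d$, let $S(\sigma)$ be the algebraic subgroup preserving the ideal generated by the components of $\sigma$. For $1\le r<l\le s$, we call $\sigma$ *$(r,l)$-rigid* if every element of $S(\sigma)$ with trivial $r$-jet has trivial $l$-jet. Rigidity of $\rho_q$ does not depend on the choice of $\rho$.

**Lemma 2.1.** *If $k(M,q)\le r<l$, then $\rho_q$ is $(r,l)$-rigid for all large $s$.*

*Proof.* Take $q=0$, and let $I\subset\mathbb C[[x]]$ be the ideal generated by $\rho$. Let $\mathfrak a_s$ be the space of derivations $X(Z)\cdot\partial_Z+Y(\zeta)\cdot\partial_\zeta$ of $\mathcal R_s$ that preserve the image of $I$ and whose coefficients vanish to order at least $r+1$. The inverse limit $\mathfrak a$ consists of the formal vector fields of this form that preserve $I$.

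The space $\mathfrak a$ is stable under the antilinear involution $(X,Y)\mapsto(\bar Y,\bar X)$, so it is spanned by elements $(X,\bar X)$. For such an element, $\exp X$ is a formal automorphism of $(M,0)$ with trivial $r$-jet. Hence $X=0$, and $\mathfrak a=0$. Since the $\mathfrak a_s$ are finite dimensional, the image of $\mathfrak a_s$ in $\mathfrak a_l$ equals that of $\mathfrak a$ for large $s$, and is therefore zero.

Let $h\in S(\rho_0)$ have trivial $r$-jet. The automorphism $h^*$ of $\mathcal R_s$ is unipotent, so $\log h^*$ is a derivation and a polynomial in $h^*-1$. It preserves the image of $I$ and the two subalgebras generated by $Z$ and by $\zeta$, and thus lies in $\mathfrak a_s$. Its image in $\mathfrak a_l$ vanishes, so $h$ has trivial $l$-jet. $\square$

Suppose that $\rho$ is a defining function along a connected open set $U\subset M$. Let $\mathcal Y_U\subset\mathcal R_s^d$ be the complex Zariski closure of $\{\rho_q:q\in U\}$. It is irreducible, because the real analytic functions on $U$ form an integral domain.

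**Lemma 2.2.** *If $M$ satisfies* (D), *there are integers $1\le r<s$ such that each $\mathcal Y_U$ has a nonempty Zariski open subset $\mathcal Y_U^0$ consisting of $(r,r+1)$-rigid elements.*

*Proof.* By a theorem of Baouendi, Rothschild and Zaitsev [BRZ, Theorem 1.1], a connected real analytic submanifold $M\subset\mathbb C^N$ has a closed proper real analytic subset $V$ such that, for $q\notin V$, every finite jet of a formal automorphism of $(M,q)$ is the jet of a convergent automorphism. Thus $k(M,q)<\infty$ on $O\setminus V$. By Lemma 2.1 and Baire's theorem, there are $r<s$ for which
$$E=\{q\in M:\rho_q\text{ is }(r,r+1)\text{-rigid}\}$$
is somewhere dense.

The set of all $(r,r+1)$-rigid $\sigma$ is constructible, by Chevalley's theorem. Indeed, its complement is the projection of the set of triples $(\sigma,h,A)$ such that $\sigma\circ h=A\sigma$ and $h$ has trivial $r$-jet but nontrivial $(r+1)$-jet.

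Suppose that $E\cap U$ is somewhere dense. By analyticity, the rigid elements are then Zariski dense in $\mathcal Y_U$, so they contain a nonempty Zariski open subset of it. It follows in turn that $E$ is dense in $U$. Since $M$ is connected, this passes along chains of overlapping sets to every $U$. $\square$

**Proposition 2.3.** *Assume* (D), *and let $\rho$ be a defining function near $p\in M$. There are integers $1\le r<s$, a polynomial $D$, and polynomial maps $P_\alpha$, $|\alpha|=r+1$, with the following properties. If $H$ is any germ of a biholomorphism at $p$, $h$ is its complexification, and $\rho'$ is a defining function of $H(M)$, then*
$$D\big(\rho_x,\rho'_{h(x)},\eta_x^r(h)\big)\,\partial^\alpha h(x)=P_\alpha\big(\rho_x,\rho'_{h(x)},\eta_x^r(h)\big)\tag{2.4}$$
*for $x\in\mathcal M$ near $p$. Moreover, $\delta(x)=D(\rho_x,\rho_x,\mathbf 1)$ does not vanish identically on $(\mathcal M,p)$.*

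*Proof.* Take $r,s$ from Lemma 2.2 and a connected neighborhood $U$ of $p$ in $M$. The pairs $g=(h,A)\in(G^s\times G^s)\times GL_d(\mathcal R_s)$ form a connected algebraic group $\Gamma$ (a semidirect product), which acts linearly on $\mathcal R_s^d$ by $g\sigma=(A\sigma)\circ h^{-1}$. Write $g^{(j)}$ for the $j$-jet of $h$, and put
$$\Phi(\sigma,g)=(\sigma,g\sigma,g^{(r)}).$$
If $\sigma\in\mathcal Y_U^0$ and $\Phi(\sigma,g_1)=\Phi(\sigma,g_2)$, then rigidity applied to $g_1^{-1}g_2$ gives $g_1^{(r+1)}=g_2^{(r+1)}$.

A regular function on an irreducible complex variety that is constant on the fibers of a morphism to affine space is a rational function of the components of that morphism. This is because a dominant, generically injective morphism is birational in characteristic zero. Applying this on $\mathcal Y_U^0\times\Gamma$, we find a polynomial $D_0$ and a polynomial map $P_0$ with
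$$D_0(\Phi(\sigma,g))\,g^{(r+1)}=P_0(\Phi(\sigma,g)),\qquad D_0\circ\Phi\not\equiv0.$$
Here the jet is regarded as the vector of its coordinates. By density, the identity holds on $\mathcal Y_U\times\Gamma$.

Choose $g_0$ with $D_0(\Phi(\cdot,g_0))\not\equiv0$ on $\mathcal Y_U$, and replace $g$ by $g_0g$. Now $\Phi(\sigma,g_0g)$ is a polynomial in $\Phi(\sigma,g)$, and $g^{(r+1)}$ is a polynomial in $(g_0g)^{(r+1)}$. Taking for $D(\Phi(\sigma,g))$ a sufficiently high power of $D_0(\Phi(\sigma,g_0g))$, we obtain
$$D(\Phi(\sigma,g))\,g^{(r+1)}=P(\Phi(\sigma,g)),\qquad D(\sigma,\sigma,\mathbf 1)\not\equiv0\ \text{ on }\mathcal Y_U .$$
The second statement gives $\delta\not\equiv0$ on $U$, hence near $p$.

For $q\in M$ near $p$, the Taylor expansion of $\rho'\circ h=A\rho$ at $q$ provides $g\in\Gamma$ with $g\rho_q=\rho'_{h(q)}$ and $g^{(s)}=\eta^s_q(h)$. So (2.4) holds on $M$ near $p$, and therefore on $\mathcal M$. $\square$

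## §3 Second part of the proof: singular differential equations

In this section $t$ is a complex variable, vectors carry the maximum norm, and $\|u\|_R=\max_{|t|=R}|u(t)|$. Let $\mathcal O_n(R)$ denote the scalar or vector functions that are holomorphic near $\{|t|\le R\}$ and are $O(t^n)$ at $0$.

**Lemma 3.1.** *Let $\lambda\in t^{-1}\mathbb C[t^{-1}]$ and $\varepsilon>0$. There are $n$ and $R_0>0$ such that*
$$\|u\|_R\le\varepsilon\,\|tu'-\lambda u\|_R\qquad\text{for } 0<R\le R_0,\ u\in\mathcal O_n(R).$$

*Proof.* Put $g=tu'-\lambda u$. If $\lambda=0$, the Schwarz lemma and radial integration give $\|u\|_R\le\|g\|_R/n$. Otherwise let $q\ge1$ be the order of the pole of $\lambda$, and take $n>q$. Then $|g(t)|\le(|t|/R)^{n-q}\|g\|_R$ for $|t|\le R$. Choose $R_0$ so that $\lambda\neq0$ and $|t\lambda'/\lambda+q|\le1/4$ for $0<|t|<2R_0$.

Fix $t_0$ with $|t_0|=R$. Choose a sign $\pm$ and a value of the argument so that $\pm\arg\lambda(t_0)\in[0,\pi]$. Consider the curve $t(\tau)$, $\tau\ge0$, given by
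$$\dot t/t=\mp i\,|\lambda(t)|/\lambda(t),\qquad t(0)=t_0,$$
and put $\vartheta(\tau)=\pm\arg\lambda(t(\tau))$, continued along the curve. Then $\dot t/t=-\sin\vartheta\mp i\cos\vartheta$, so that
$$\frac{d}{d\tau}\log|t|=-\sin\vartheta,\qquad|\dot\vartheta-q\cos\vartheta|\le\tfrac14 .$$
Thus $\dot\vartheta\ge1/4$ when $\vartheta\in[0,\pi/3]$, and $\dot\vartheta\le-1/4$ when $\vartheta\in[2\pi/3,\pi]$. So $\vartheta$ stays in $[0,\pi]$, at distance at least $\min(\tau/4,\pi/3)$ from the endpoints. The curve therefore exists for all $\tau\ge0$, and
$$Re^{-\tau}\le|t(\tau)|\le Re^{-I(\tau)},\qquad I(\tau)=\int_0^\tau\sin\big(\min(\tau'/4,\pi/3)\big)\,d\tau'.$$

Along the curve, $\dot u=\mp i|\lambda|u+g\,\dot t/t$. This equation has an integrating factor of modulus one, and $u(t(\tau))\to0$ as $\tau\to\infty$. Hence
$$|u(t_0)|\le\int_0^\infty|g(t(\tau))|\,d\tau\le\|g\|_R\int_0^\infty e^{-(n-q)I(\tau)}\,d\tau .$$
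The last integral tends to $0$ as $n\to\infty$, by dominated convergence. $\square$

**Lemma 3.2.** *Let $L(t)$ be a square matrix of meromorphic germs at $0$. There are integers $n,b\ge0$ and constants $C,R_0>0$ such that*
$$\|y\|_R\le CR^{-b}\|y'-Ly\|_R\qquad\text{for } 0<R\le R_0,\ y\in\mathcal O_n(R).\tag{3.3}$$

*Proof.* We use the Hukuhara–Turrittin–Levelt theorem (see [PS, Theorem 3.1]). It provides an integer $j\ge1$ and an invertible matrix $\hat T$ over $\mathbb C((w))$ such that, with $\tilde L(w)=jw^jL(w^j)$,
$$\hat T^{-1}(\tilde L\hat T-w\hat T')=\operatorname{diag}(\lambda_i)+B_0,$$
where $\lambda_i\in w^{-1}\mathbb C[w^{-1}]$ and $B_0$ is constant. Let $T$ be a truncation of $\hat T$ of sufficiently high order. The same formula then holds for $T$, with $B_0$ replaced by a matrix $B(w)$ holomorphic near $0$.

For $u(w)=T(w)^{-1}y(w^j)$ we have
$$wu'-\operatorname{diag}(\lambda_i)u=Bu+f,\qquad f(w)=jw^jT(w)^{-1}(y'-Ly)(w^j).$$
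Choose $\varepsilon$ with $\varepsilon\|B(w)\|\le1/2$ near $0$. If $n$ is large, $u$ vanishes to an order high enough for Lemma 3.1 to apply to each component. We get $\|u\|\le2\varepsilon\|f\|$ on the circle $|w|=R^{1/j}$, for all $R$ below a bound independent of $y$. Since $T$ and $T^{-1}$ are meromorphic, (3.3) follows. $\square$

**Proposition 3.4.** *Let $\mathcal D(t,y,\omega)$ and $\mathcal P(t,y,\omega)$ be holomorphic near the origin, with $\mathcal D$ scalar, $\mathcal D(t,0,0)\not\equiv0$ and $\mathcal P(t,0,0)\equiv0$. There is an integer $\kappa\ge1$, and for each $C_1\ge1$ a number $R_1\in(0,1)$, with the following property. Let $\omega(t,y)$ be holomorphic for $|t|,|y|<1/C_1$, with $|\omega|\le C_1(|t|+|y|)^{2\kappa}$. Let $y(t)=O(t^{\kappa+1})$ be a holomorphic germ satisfying*
$$\mathcal D(t,y,\omega(t,y))\,y'=\mathcal P(t,y,\omega(t,y)).\tag{3.5}$$
*Then:*

(i) *$y$ extends holomorphically to $|t|<R_1$, and $|y(t)|\le|t|^\kappa$ there;*

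(ii) *if $\omega(t,y(t))=O(t^l)$, then $y(t)=O(t^{l-\kappa})$.*

*Proof.* Let $a$ be the order of $\mathcal D(t,0,0)$ at $0$. Apply Lemma 3.2 to $L=\mathcal P_y(t,0,0)/\mathcal D(t,0,0)$, and set $\kappa=\max(n,2a+b+1)$. The constants $c,C_2,C_3,R_1$ below depend only on $\mathcal D$, $\mathcal P$ and $C_1$. We have
$$\mathcal D=\mathcal D(t,0,0)+O(|y|+|\omega|),\qquad\mathcal P=\mathcal P_y(t,0,0)y+O(|y|^2+|\omega|).$$
Substitute $\omega=\omega(t,y)$. For small $R_1<\min(R_0,1/C_1)$ we get $|\mathcal D|\ge c|t|^a$, with $c>0$, on
$$\mathcal W=\{(t,y):0<|t|\le R_1,\ |y|\le|t|^\kappa\}.$$
So $F=\mathcal P/\mathcal D$ is holomorphic near $\mathcal W$, and $|F-Ly|\le C_2|t|^{-2a}(|y|^2+|\omega|)$ on $\mathcal W$.

Let $R_*\le R_1$ be the largest number such that $y$ is holomorphic and satisfies $|y|\le|t|^\kappa$ on $|t|<R_*$. It is positive, and (3.5) persists on this disc. For $R<R_*$, (3.3) gives
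$$\|y\|_R\le CC_2R^{-2a-b}\big(\|y\|_R^2+\|\omega(\cdot,y(\cdot))\|_R\big)\le C_3R^{\kappa+1}.\tag{3.6}$$
We may assume that $R_1$ was chosen with $C_3R_1\le1/2$. Then $|y|\le\frac12|t|^\kappa$ for $|t|<R_*$.

Suppose that $R_*<R_1$. The points $(t,y(t))$ with $R_*/2\le|t|<R_*$ lie in a compact subset of $\mathcal W$. Cauchy's existence theorem for $y'=F(t,y)$ gives a positive lower bound for the radius of convergence of $y$ at all these points. So $y$ extends to a larger disc, and by continuity $|y|\le|t|^\kappa$ remains true slightly beyond $R_*$. This contradiction proves (i).

For (ii), the first inequality in (3.6) yields $\|y\|_R\le CC_2R\|y\|_R+O(R^{l-\kappa})$. For small $R$ the first term on the right can be absorbed on the left. $\square$

## §4 End of the proofs of Theorems 1 and 2

We need a uniform version of a known convergence criterion for composite power series (cf. [EH]).

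**Lemma 4.1.** *Let $\psi:(\mathbb C^\mu,0)\to(\mathbb C^N,0)$ be holomorphic and of generic rank $N$. Then $f\mapsto f\circ\psi$ is injective on formal series. If $f_\nu$ are holomorphic germs and $\{f_\nu\circ\psi\}$ is bounded, then $\{f_\nu\}$ is bounded.*

*Proof.* At a general point $w$, the map $d\psi(w)$ is onto and $d\psi(w)w\ne0$. Restricting $\psi$ to a suitable linear subspace containing $w$, we may assume that $\mu=N$ and $J=\det d\psi\not\equiv0$. By Cramer's rule there are holomorphic vector fields $Y_i$ with
$$J\cdot(\partial_if)\circ\psi=Y_i(f\circ\psi).\tag{4.2}$$
If $f\circ\psi=0$, this gives $(\partial^\alpha f)\circ\psi=0$ for all $\alpha$, and so $f=0$.

Choose linear coordinates with $J(w_1,0)\not\equiv0$. Take a small polydisc $\Delta=\{|w_i|<r_i\}$ on which the $f_\nu\circ\psi$ are uniformly bounded. We can arrange that $J(w_1,0)\neq0$ for $0<|w_1|\le r_1$, and that $J\ne0$ on $\bar\Delta\cap\{|w_1|\ge r_1/2\}$. If $g$ is holomorphic on $\Delta$ and $g/J$ is holomorphic near $0$, then $g/J$ is holomorphic on $\Delta$, since the remainder in the Weierstrass division vanishes. By (4.2) and induction, all $g_\alpha=(\partial^\alpha f_\nu)\circ\psi$ extend to $\Delta$.

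The maximum principle in $w_1$ and the Cauchy estimates now give
$$\sup_{\tau\Delta}|g_{\alpha+e_i}|\le\frac{C}{\tau'-\tau}\sup_{\tau'\Delta}|g_\alpha|,\qquad\tfrac12\le\tau<\tau'\le1,$$
with $C$ independent of $\alpha$ and $\nu$. Using $|\alpha|$ equal steps, we get $|\partial^\alpha f_\nu(0)|\le(2C|\alpha|)^{|\alpha|}\sup_\Delta|f_\nu\circ\psi|$. The lemma follows, since $|\alpha|^{|\alpha|}\le(eN)^{|\alpha|}\alpha!$. $\square$

From now on $M$ satisfies (D) and $p=0$. Split the coordinates $x$ into two groups $(x',x'')\in\mathbb C^\mu\times\mathbb C^d$, $\mu=2N-d$, so that $\mathcal M$ is a graph $x''=\theta(x')$. Put $\rho=x''-\theta(x')$ and $\varphi(x')=(x',\theta(x'))$, and let $\psi$ be the $Z$-component of $\varphi$.

The map $\psi$ has generic rank $N$. If not, then by analyticity and connectedness the projection of $\mathcal M$ to the $Z$-space has rank less than $N$ along all of $M$. Near a point of $O$ where this rank is maximal, $M$ then lies in a complex hypersurface $\{f=0\}$. The automorphisms $Z\mapsto Z+f(Z)^jv$, with $j\ge2$ and $v\ne0$, contradict (D).

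**Proposition 4.3.** *There is an integer $m$ such that $k(M,0)\le m$ and the following holds. Let $K_\nu$ be biholomorphisms of $(\mathbb C^N,0)$ with trivial $m$-jet, and write the complexification of $K_\nu(M)$ as $x''=\theta_\nu(x')$. If $\{\theta_\nu\}$ is bounded, so is $\{K_\nu\}$.*

*Proof.* Let $r,s,\delta$ be as in Proposition 2.3. Consider a biholomorphism $K$ of $(\mathbb C^N,0)$ with trivial $r$-jet and complexification $h$. Let $\rho'=x''-\theta_K(x')$ define $K(M)$. For $v\in\mathbb C^\mu$ put
$$y_\beta(t)=\partial^\beta(h-\mathrm{id})(\varphi(tv)),\quad0\le|\beta|\le r,\qquad\omega(t,y)=(\rho'-\rho)_{\varphi(tv)+y_0}\in\mathcal R_s^d .$$
For $|\beta|<r$, the chain rule expresses $y_\beta'$ linearly in $y=(y_\beta)$. For $|\beta|=r$, it expresses $y'_\beta$ through the derivatives of $h$ of order $r+1$, to which (2.4) applies. At $x=\varphi(tv)$ the three arguments in (2.4) are
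$$\rho_{\varphi(tv)},\qquad\rho_{\varphi(tv)+y_0}+\omega(t,y),\qquad\mathbf 1+(y_\beta)_{|\beta|\ge1}.$$
Thus $y$ satisfies an equation (3.5) in which $\mathcal D$ and $\mathcal P$ depend on $v$ but not on $K$. We have $\mathcal D(t,0,0)=\delta(\varphi(tv))$, and the case $K=\mathrm{id}$ shows that $\mathcal P(t,0,0)\equiv0$.

Proposition 3.4 therefore applies for all $v$ outside the zero set of the lowest homogeneous part of $\delta\circ\varphi$, and gives an integer $\kappa(v)$. By Baire's theorem, $\kappa(v)$ has a constant value $\kappa$ on some nonmeager set $\mathcal V\subset\mathbb C^\mu$. Set
$$m=2\kappa+s.$$
If $K$ has trivial $m$-jet, then $\theta_K-\theta=O(|x'|^{m+1})$. Hence $y=O(t^{\kappa+1})$ and $\omega=O((|t|+|y|)^{2\kappa})$, as Proposition 3.4 requires.

Let $\hat H$ be a formal automorphism of $(M,0)$ with trivial $m$-jet, and let $K$ be its Taylor polynomial of degree $l\ge m$. The formal map $K\circ\hat H^{-1}$ sends $M$ to $K(M)$ and has trivial $l$-jet, so $\theta_K-\theta=O(|x'|^{l+1})$. By Proposition 3.4(ii),
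$$(\hat H-\mathrm{id})(\psi(tv))=O(t^{l+1-s-\kappa}),\qquad v\in\mathcal V.$$
Since $l$ is arbitrary, every homogeneous part of $(\hat H-\mathrm{id})\circ\psi$ vanishes on $\mathcal V$, and so identically. By Lemma 4.1, $\hat H=\mathrm{id}$. Thus $k(M,0)\le m$.

Now suppose that $\{\theta_\nu\}$ is bounded. For each $v\in\mathcal V$, the Cauchy estimates give one constant $C_1$ that serves for all $K_\nu$, and hence one radius $R_1(v)$. As $\mathcal V$ is nonmeager, there is $R>0$ such that $\{v\in\mathcal V:R_1(v)>R\}$ is dense in some ball $B=\{|v-v_0|\le\varepsilon\}$.

Expand $(K_\nu-\mathrm{id})\circ\psi=\sum_jf_{\nu j}$ into homogeneous polynomials. Proposition 3.4(i) and the Cauchy estimates in $t$ give $|f_{\nu j}|\le R^{-j}$ on a dense subset of $B$, hence on $B$. Since $f_{\nu j}(w)$ is the coefficient of $z^j$ in $f_{\nu j}(v_0+zw)$, we obtain $|f_{\nu j}(w)|\le(\varepsilon R)^{-j}$ for $|w|\le1$. Thus $\{(K_\nu-\mathrm{id})\circ\psi\}$ is bounded, and Lemma 4.1 completes the proof. $\square$

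*Proof of Theorem 2.* Take $m$ from Proposition 4.3, and let $T_\nu$ be the Taylor polynomial of degree $m$ of $H_\nu$ at $0$. Then $T_\nu\to T$, where $T(0)\in M'$ and $dT(0)$ is invertible. The germ $K_\nu=T_\nu^{-1}\circ H_\nu$ has trivial $m$-jet.

Let $\rho'$ define $M'$ near $T(0)$. For large $\nu$, the function $\rho_\nu=\rho'(T_\nu(Z),\bar T_\nu(\zeta))$ defines $K_\nu(M)$ at $0$. These functions converge near $0$ to $\rho_\infty=\rho'(T,\bar T)$. The differential $d\rho_\infty(0)$ has rank $d$, and it vanishes on $T_0\mathcal M$ because each $d\rho_\nu(0)$ does. So $\partial\rho_\infty/\partial x''(0)$ is invertible. By the implicit function theorem, with the coefficients of $T_\nu$ and $\bar T_\nu$ as parameters, $\{\theta_\nu\}$ is bounded. Hence $\{K_\nu\}$ and $\{H_\nu\}$ are bounded.

By Montel's theorem, every subsequence of $H_\nu$ has a further subsequence converging uniformly on a fixed ball. Each limit sends $M$ into $M'$ and has Taylor polynomial $T$. Since $k(M,0)\le m$, all these limits coincide. $\square$

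*Proof of Theorem 1.* We know that $k(M,0)<\infty$. If $H_0\in\mathcal F$, then $\mathcal F=H_0\circ\operatorname{Aut}(M,0)$. As in [BER1], it therefore suffices to treat $\mathcal F=\operatorname{Aut}(M,0)$.

Let $k\ge k(M,0)$, so that $\eta^k$ is a continuous injective homomorphism on $\mathcal F$. We claim that if $H_\nu\in\mathcal F$ and $\eta^k(H_\nu)$ converges in $G^k$, then $H_\nu$ converges in $\mathcal F$. For $k\ge m$ this follows from Theorem 2. For $k<m$, use Lemma 2.1 to choose $s$ so that $\rho_0$ is $(k,m)$-rigid. The projection $S(\rho_0)\to G^k\times G^k$ is a morphism of algebraic groups, so it has closed image and is open onto that image. By rigidity, the projection to $G^m\times G^m$ factors through it, necessarily by a continuous map. Hence $\eta^m(H_\nu)$ converges, and Theorem 2 applies again.

It follows that $\Sigma$ is a closed subgroup of $G^k$, hence a real analytic Lie subgroup, and that $\eta^k:\mathcal F\to\Sigma$ is a homeomorphism. Moreover, compact subsets of $\Sigma$ correspond to bounded sets of germs.

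Let $H_\tau\in\mathcal F$ correspond to a one-parameter subgroup of $\Sigma$. For every $l$, $\eta^l(H_\tau)$ is a continuous, hence smooth, one-parameter subgroup of $G^l$. So there is a formal vector field $X$ with $\partial_\tau H_\tau=(\partial_ZH_\tau)X$. Integration gives
$$H_\varepsilon-\mathrm{id}=\Big(\int_0^\varepsilon\partial_ZH_\tau\,d\tau\Big)X .$$
The matrix on the right is holomorphic near $0$, by boundedness, and it is invertible at $0$ for small $\varepsilon>0$. Thus $X$ converges, $H_\tau$ is its flow, and $X\in\mathfrak h:=\operatorname{hol}_0(M,0)$. Conversely, the flow of a nonzero element of $\mathfrak h$ gives a nontrivial one-parameter subgroup of $\Sigma$. This proves (a).

Let $X_1,\dots,X_n$ be a basis of $\mathfrak h$, and let $H\in\mathcal F$. The map $H\circ\exp(\sum\tau_jX_j)(Z)$ is holomorphic in $(Z,\tau)$ near $(0,0)$. For real $\tau$, its $k$-jet is a real analytic chart of $\Sigma$ at $\eta^k(H)$. Hence $\Psi(Z,\Lambda)=(\eta^k)^{-1}(\Lambda)(Z)$ is real analytic near $\{0\}\times\Sigma$ in $\mathbb C^N\times\Sigma$. Composing with a real analytic retraction of a neighborhood of $\Sigma$ onto $\Sigma$ gives (b).

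Finally, if $X$ and $iX$ both lie in $\mathfrak h$, then so does $fX$ for every holomorphic germ $f$. Since $\dim\mathfrak h<\infty$, this forces $X=0$. For large $k$, the $k$-jet is injective on the finite dimensional space $\mathfrak h\oplus i\mathfrak h$. Then $\Sigma$ is totally real at $\mathbf 1$, and by left translation everywhere. This proves (c). $\square$

## §5 Automorphism groups of compact CR manifolds

Lie group structures on global automorphism groups were obtained in [BRWZ] and [LMZ] for classes of manifolds that are minimal at every point. In the compact case, Theorem 2 shows that minimality at one point is enough.

**Theorem 3.** *Let $M$ be a compact, connected, generic real analytic submanifold of a complex manifold. Suppose that $M$ is holomorphically nondegenerate and minimal at some point. Then the group $\operatorname{Aut}(M)$ of real analytic CR diffeomorphisms of $M$ is a Lie group in the $C^\infty$ topology.*

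*Proof.* Every connected piece of $M$ in a coordinate chart satisfies (D). Each $g\in\operatorname{Aut}(M)$ extends uniquely to a biholomorphic germ at each $p\in M$, and the jets of this germ depend continuously on $g$.

For each $p$, take $m=m(p)$ from Theorem 2. Choose a compact neighborhood $\mathcal K_p$ of $(p,\mathbf 1)$ in $M\times G^m$, lying over a coordinate chart. By Theorem 2, the germs at $p$ of those $g$ with $(g(p),\eta_p^m(g))\in\mathcal K_p$ form a bounded set. They therefore map one ball $B_p$ about $p$ into a compact part of the chart. By the identity theorem, the extensions agree with $g$ on a fixed connected neighborhood $U_p\Subset B_p$ of $p$ in $M$.

Cover $M$ by finitely many $U_{p_i}$. Let $\mathcal N$ be the set of $g$ such that both $g$ and $g^{-1}$ satisfy the above condition at every $p_i$. This is a closed neighborhood of the identity. By Montel's theorem, each sequence in $\mathcal N$ has a subsequence along which $g_\nu$ and $g_\nu^{-1}$ converge in $C^\infty$ to mutually inverse real analytic CR maps. So $\operatorname{Aut}(M)$ is locally compact. By the theorem of Bochner and Montgomery [BM], a locally compact group acting continuously and effectively by smooth diffeomorphisms on a connected manifold is a Lie group. $\square$

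## §6 An example

The group $\Sigma$ in Theorem 1 can have infinitely many components, in which case it is not real algebraic. The hypersurface below is of the kind that Kossovskiy and Shafikov [KS] associate with irregular singular linear equations. Their Theorem B exhibits a closely related phenomenon, namely formal flows that diverge outside a discrete set of times.

**Example 6.1.** Let $Y_1,Y_2$ be solutions of $Y''+(1+x^{-2})Y=0$ on $\operatorname{Re}x>0$ that are real for real $x$ and satisfy $Y_1'Y_2-Y_1Y_2'=1$. Then
$$G(x,\xi):=Y_1(x)Y_2(\xi)-Y_2(x)Y_1(\xi)=S(x-\xi,1/\xi),$$
where $S(u,\tau)$ is defined by
$$S_{uu}+\big(1+\tau^2(1+u\tau)^{-2}\big)S=0,\qquad S(0,\tau)=0,\quad S_u(0,\tau)=1 .$$
The function $S$ is holomorphic for $|u|<4$, $|\tau|<1/4$. It has real coefficients, and $S(u,0)=\sin u$. Let $U(\cdot,\tau)$ be the inverse of $S(\cdot,\tau)$ near $0$, and put
$$Q(z,\chi,\tau)=\frac{\tau}{1+\tau U(2iz\chi,\tau)}.$$
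Write $x=1/w$ and $\xi=1/\tau$. For small $\tau>0$, the equation $w=Q(z,\chi,\tau)$ says that $x-\xi$ is small and $G(x,\xi)=2iz\chi$. Since $G$ is real and antisymmetric, $\bar Q(\chi,z,Q(z,\chi,\tau))\equiv\tau$. Thus $w=Q(z,\bar z,\bar w)$ defines a real analytic hypersurface $M\subset\mathbb C^2$ through $0$, which contains $\{w=0\}$.

Near $(0,w_0)$, with $w_0>0$ small and $Y_2(1/w_0)\ne0$, the coordinates
$$z_*=z/Y_2(x),\qquad w_*=Y_1(x)/Y_2(x)$$
transform $M$ into $\operatorname{Im}w_*=|z_*|^2$. In particular, Theorem 1 applies to $M$.

Let $u(w)$ be the holomorphic solution of $S(u,w)=0$ with $u(0)=\pi$. Put $c(w)=1/S_u(u(w),w)$ and $f(x)=x+u(1/x)$. From $G(f(x),x)=0$ and the Wronskian condition we get $Y_j(f(x))=c(w)Y_j(x)$. Hence $G(f(x),f(\xi))=c(w)c(\tau)G(x,\xi)$, and by analytic continuation
$$H(z,w)=\Big(c(w)z,\ \frac{w}{1+wu(w)}\Big)$$
belongs to $\operatorname{Aut}(M,0)$. The second component of its $n$th iterate is $w-n\pi w^2+\cdots$.

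Now let $X\in\operatorname{hol}_0(M,0)$. For an infinitesimal automorphism of the quadric, $Xw_*$ is a polynomial of degree at most two in $w_*$ plus $z_*$ times an affine function of $w_*$. Since $dw_*/dx=Y_2^{-2}$, it follows that
$$-w^{-2}Xw=Xx=V(x)+zY(x),$$
where $V$ is a quadratic form and $Y$ a linear form in $Y_1,Y_2$. The left side shows that both continue meromorphically to $x=\infty$. The leading term in the equation for $Y$ then forces $Y=0$.

The function $V$ satisfies $V'''+4(1+x^{-2})V'-4x^{-3}V=0$. Its Laurent series $\sum c_jx^{-j}$ therefore satisfies
$$4(j+2)c_{j+2}=-(j+1)(j^2+2j+4)c_j .$$
If $V\ne0$, its first nonzero coefficient must be $c_0$, and the recursion then makes the series diverge. So $V=0$, and $Xw=0$.

By Theorem 1(a), the identity component of $\operatorname{Aut}(M,0)$ preserves the function $w$. The iterates of $H$ therefore lie in pairwise distinct components.

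## References

[BER1] M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, *Parametrization of local biholomorphisms of real analytic hypersurfaces*, Asian J. Math. 1 (1997).

[BER2] M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, *CR automorphisms of real analytic manifolds in complex space*, Comm. Anal. Geom. 6 (1998).

[BER3] M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, *Real Submanifolds in Complex Space and Their Mappings*, Princeton Univ. Press, 1999.

[BER4] M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, *Rational dependence of smooth and analytic CR mappings on their jets*, Math. Ann. 315 (1999).

[BMR] M. S. Baouendi, N. Mir, L. P. Rothschild, *Reflection ideals and mappings between generic submanifolds in complex space*, J. Geom. Anal. 12 (2002).

[BRWZ] M. S. Baouendi, L. P. Rothschild, J. Winkelmann, D. Zaitsev, *Lie group structures on groups of diffeomorphisms and applications to CR manifolds*, Ann. Inst. Fourier 54 (2004).

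[BRZ] M. S. Baouendi, L. P. Rothschild, D. Zaitsev, *Equivalences of real submanifolds in complex space*, J. Differential Geom. 59 (2001); arXiv:math/0002186.

[BM] S. Bochner, D. Montgomery, *Locally compact groups of differentiable transformations*, Ann. of Math. 47 (1946).

[CM] S. S. Chern, J. K. Moser, *Real hypersurfaces in complex manifolds*, Acta Math. 133 (1974).

[EH] P. M. Eakin, G. A. Harris, *When $\Phi(f)$ convergent implies $f$ is convergent*, Math. Ann. 229 (1977).

[E] P. Ebenfelt, *On the analyticity of CR mappings between nonminimal hypersurfaces*, Math. Ann. 322 (2002).

[EKL] P. Ebenfelt, I. Kossovskiy, B. Lamel, *The equivalence theory for infinite type hypersurfaces in $\mathbb C^2$*, arXiv:1811.01649.

[ELZ] P. Ebenfelt, B. Lamel, D. Zaitsev, *Finite jet determination of local analytic CR automorphisms and their parametrization by 2-jets in the finite type case*, Geom. Funct. Anal. 13 (2003).

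[G] M. Gromov, *Rigid transformations groups*, in Géométrie différentielle (Paris, 1986), Hermann, 1988.

[J] R. Juhlin, *Determination of formal CR mappings by a finite jet*, Adv. Math. 222 (2009).

[JL1] R. Juhlin, B. Lamel, *Automorphism groups of minimal real-analytic CR manifolds*, J. Eur. Math. Soc. 15 (2013).

[JL2] R. Juhlin, B. Lamel, *On maps between nonminimal hypersurfaces*, Math. Z. 273 (2013).

[KS] I. Kossovskiy, R. Shafikov, *Divergent CR-equivalences and meromorphic differential equations*, J. Eur. Math. Soc. 18 (2016); arXiv:1309.6799.

[K] R. T. Kowalski, *Rational jet dependence of formal equivalences between real-analytic hypersurfaces in $\mathbb C^2$*, Pacific J. Math. 220 (2005).

[LM1] B. Lamel, N. Mir, *Parametrization of local CR automorphisms by finite jets and applications*, J. Amer. Math. Soc. 20 (2007).

[LM2] B. Lamel, N. Mir, *Finite jet determination of local CR automorphisms through resolution of degeneracies*, Asian J. Math. 11 (2007).

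[LM3] B. Lamel, N. Mir, *Two decades of finite jet determination of CR mappings*, Complex Anal. Synerg. 8 (2022), article 19.

[LMZ] B. Lamel, N. Mir, D. Zaitsev, *Lie group structures on automorphism groups of real-analytic CR manifolds*, Amer. J. Math. 130 (2008).

[PS] M. van der Put, M. F. Singer, *Galois Theory of Linear Differential Equations*, Springer, 2003.

[Z1] D. Zaitsev, *Germs of local automorphisms of real-analytic CR structures and analytic dependence on $k$-jets*, Math. Res. Lett. 4 (1997).

[Z2] D. Zaitsev, *Unique determination of local CR-maps by their jets: a survey*, Rend. Mat. Acc. Lincei (9) 13 (2002).
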